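# A Polynomial-Time O(log n)-Approximation for Asymmetric A Priori TSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** Christalla, Puhlmann and Traub gave a randomized $O(\log^8 n)$-approximation for Asymmetric A Priori TSP that runs in time $n^{O(\log n)}$. They asked whether a polylogarithmic ratio is possible in polynomial time. We give a deterministic polynomial-time $O(\log n)$-approximation. We also show that the exponent of $\log n$ cannot be lowered unless 3SAT with $m$ clauses can be solved in time $2^{O(m^{1-\delta})}$ for some $\delta>0$.

## 1. Introduction

An instance consists of a set $V$ of $n$ vertices, rational activation probabilities $p_v$, and nonnegative integer costs $c(u,v)$. The costs satisfy the triangle inequality and $c(v,v)=0$, but need not be symmetric. Each vertex belongs to the active set $A$ independently with probability $p_v$. For a tour $T$ on $V$, let $T[A]$ be its shortcut to $A$. We want to minimize $\mathbb E[c(T[A])]$, and we call the minimum $\mathrm{OPT}$. Write $p(Y)=\sum_{v\in Y}p_v$. Logarithms have base 2.

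**Previous results.** Symmetric costs admit constant-factor approximations [2, 3, 4], with a randomized ratio below 3.1 [2]. For asymmetric costs, the best results I know are those of Christalla, Puhlmann and Traub [1]:

| | Ratio | Time | Type |
|---|---|---|---|
| [1] | $O(\sqrt n)$ | polynomial | deterministic |
| [1], main theorem | $O(\log^8 n)$ | $n^{O(\log n)}$ | randomized |
| This paper | $O(\log n)$ | polynomial | deterministic |

**Theorem 1.** For every fixed $\varepsilon\in(0,1]$, Asymmetric A Priori TSP has a deterministic polynomial-time algorithm with approximation ratio
$$O\big(\log^\varepsilon n+\log(2+p(V))\big).$$
In particular, the ratio is $O(\log n)$.

**Theorem 2.** Let $0\le\gamma<1$. If the problem has a polynomial-time $O(\log^\gamma n)$-approximation, then for every $\theta>1/(2-\gamma)$, 3SAT with $m$ clauses can be solved in time $2^{O(m^\theta)}$.

Theorem 1 answers the question in the conclusion of [1]. The degree of the polynomial is a large constant depending on $\varepsilon$. Theorem 2 is an unconditional implication and does not assume the Exponential Time Hypothesis. Hypotheses that exclude running times $2^{m^{1-\delta}}$ are discussed in [9, 10].

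**Method.** Following [1], we bound the costs of many pairs by routing them through *hubs* at several scales. Remembering an arbitrary hub at every scale takes quasi-polynomially many states. The new idea is that hubs can be chosen with short descriptions.

If many points could serve as a given hub, a small hitting set contains one of them. If few could, then knowing the hubs sharply restricts the nearby points of the optimum, which shortens the descriptions at finer scales. For most positions, the hubs at all scales together need only $O(\log n)$ bits.

**Credit and tools.** Replacing vertices by copies comes from [1, 2]. The cost of pairs within $k$ hops, and the averaging over intermediate points, come from [1]. Our tours are a variant of master routes [3]. The potential argument resembles mistake-bound analyses [11]. We use three external results:

- Metric ATSP has a deterministic polynomial-time constant-factor approximation [5] (see also [6]).
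- A minimum mean cycle in a digraph can be found in polynomial time [7].
- The nearly linear PCP theorem [8], stated in Section 4.

Notation introduced inside a section is local to it, except that for a sequence $B=(v_1,\dots,v_m)$ we always write
$$Q(B)=\sum_{i<j}c(v_i,v_j).$$

## 2. Finding a cheap sequence

**Theorem 3.** Fix $\varepsilon\in(0,1]$ and let $\beta=1/704$. There are a function $\alpha(n)=O(\log^\varepsilon n)$ and a deterministic polynomial-time algorithm with the following properties. The input is a set $U$ of at most $n$ points with costs as above, an integer $s\ge1$, and a rational $\rho\ge0$.

- The algorithm either fails or returns a sequence of $\lceil\beta s\rceil$ distinct points with $Q\le\alpha(n)\rho s$.
- It does not fail if some sequence of $s$ distinct points has $Q\le\rho s$.

### 2.1 Normalization

If $n$ is below a constant depending on $\varepsilon$, use exhaustive search. If $s>|U|$, fail. If $s\le704$, return one point.

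Otherwise, consider the promised sequence. The *share* of a point is the sum of the terms of $Q$ that involve it. At least half of the points have share at most $4\rho$. Replace $s$ by the largest power of 8 that is at most $s/2$, and keep that many low-share points, in order. Call them $x_0,\dots,x_{s-1}$.

Summing $c(x_i,x_j)\le c(x_i,x_l)+c(x_l,x_j)$ over $i\le l\le j$ gives $(j-i+1)c(x_i,x_j)\le8\rho$. After replacing $\rho$ by $16\rho$, we have $s\ge64$ and
$$\sum_{i<j}c(x_i,x_j)\le\rho s,\qquad c(x_i,x_j)\le\frac{\rho}{j-i}\quad(i<j).\tag{1}$$
Deleting points does not increase $Q$. It therefore suffices to find at least $s/44$ distinct points with $Q=O(\log^\varepsilon n)\rho s$.

Add dummy points $\bot,\top$ to $U$. Set $c(\bot,u)=c(u,\top)=0$ for all $u$, and set all other new costs to the largest old cost. The triangle inequality still holds. Put $x_i=\bot$ for $i<0$ and $x_i=\top$ for $i\ge s$. Then (1) holds over all integer indices.

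Define
$$L=\lceil\log(n+2)\rceil,\quad \kappa=\lfloor(\varepsilon/18)\log L\rfloor,\quad M=64^\kappa\le L^{\varepsilon/3},\quad t_{\max}=\lceil L/\kappa\rceil+1,$$
$$H=L+t_{\max}\log(2L^2),\qquad C=(1+H)^{1/\kappa},\qquad K=\lceil200CH\rceil.$$
Then $t_{\max}=O(L/\log L)$, $H=O(L)$, $C=O(1)$ and $K=O(L)$. We may assume $\kappa\ge1$ and $1+H\le L^2$.

### 2.2 Polynomially many states

A *weighting* is a positive function $\mu$ on $U$ with total weight at most 1. We start from the constant weighting $2^{-L}$ and use two operations.

**Update.** Given $r,r'\in U$, let
$$F_u=\{v:\ c(r,v)+c(v,r')\le c(r,u)+c(u,r')\}.$$
Define $\mu[r,r'](u)$ by rounding $\mu(u)/(L^2\mu(F_u))$ down to a power of two. Thus
$$\mu[r,r'](u)\ \ge\ \frac{\mu(u)}{2L^2\mu(F_u)}\ \ge\ \frac{\mu(u)}{2L^2}.\tag{2}$$
Over at most $t_{\max}$ successive updates, all weights therefore stay at least $2^{-H}$.

Each of these updates gives a weighting. To see this, sort the points by $c(r,u)+c(u,r')$ and let $P_1<P_2<\cdots$ be the partial sums of $\mu$. Then
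$$\sum_u\frac{\mu(u)}{\mu(F_u)}\le1+\sum_{j\ge2}\frac{P_j-P_{j-1}}{P_j}\le1+\ln\frac1{P_1}\le L^2.$$

**Nets.** An *ellipse* is a nonempty set of the form $\{u:c(y,u)+c(u,y')\le R\}$. There are at most $2^{3L}$ ellipses. For an integer $\ell\ge0$, let $\mathrm{Net}(\mu,\ell)$ be the greedy hitting set, with fixed tie-breaking, for all ellipses of weight at least $2^{-\ell}$. By averaging, each greedy choice hits at least a $2^{-\ell}$ fraction of the remaining ellipses. Hence $|\mathrm{Net}(\mu,\ell)|\le3L2^\ell$.

**Scales.** A *scale sequence* consists of powers of 8,
$$s=s_0>s_1>\dots>s_t=1,\qquad s_{h-1}\le Ms_h,\qquad t\le t_{\max}.$$
There are at most $s$ scale sequences, and the algorithm tries all of them.

*Window* $J\in\mathbb Z$ of level $h$ is the interval of positions $[Js_h,(J+1)s_h)$. Write $J_h(i)=\lfloor i/s_h\rfloor$, and let $J^\uparrow$ be the window of level $h-1$ that contains window $J$.

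We assign hubs $r_{h,J}$ and weightings $\mu_{h,J}$ to windows by the following rules, starting from $\mu_{0,J}\equiv2^{-L}$.

- **(R1)** A window to the left of $[0,s)$ has hub $\bot$, and a window to the right has hub $\top$. For these windows, $\ell_{h,J}=0$.
- **(R2)** For any other window, choose an integer $\ell_{h,J}\ge0$ and a hub $r_{h,J}\in\mathrm{Net}(\mu_{h-1,J^\uparrow},\ell_{h,J})$.
- **(R3)** Set $\mu_{h,J}=\mu_{h-1,J^\uparrow}[r_{h,J-2},r_{h,J+2}]$.

A *state* consists of a position $i\in[0,s)$ and choices of $\ell_{h,J}$ and $r_{h,J}$ for $1\le h\le t$ and $|J-J_h(i)|\le3$. The choices must obey the rules and satisfy $\sum\ell_{h,J}\le K$.

A state determines all the weightings it needs. Inductively, (R3) determines $\mu_{h,J}$ for $|J-J_h(i)|\le1$, and these three windows contain the seven relevant windows of level $h+1$.

At each position there are at most $2^{K+7t}$ choices of the integers $\ell_{h,J}$. Each allows at most $(3L)^{7t}2^K$ choices of hubs. So there are $2^{O(L)}=n^{O(1)}$ states, and they can be listed in polynomial time.

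For a state $\tau$ at position $i$, define
$$\mathrm{in}_\tau(v)=\sum_{h=1}^ts_{h-1}\,c(r_{h,J_h(i)-2},v),\qquad \mathrm{out}_\tau(v)=\sum_{h=1}^ts_{h-1}\,c(v,r_{h,J_h(i)+2}).$$

### 2.3 Good hubs have short descriptions

Put $\rho_1=200M^2\rho$.

**Lemma 4.** If (1) holds, there are a scale sequence, hubs for all windows obeying (R1)–(R3), and a set $G\subseteq[0,s)$ of at least $s/2$ positions with these properties.

- **(a)** For each $i\in G$, the choices around $i$ form a state $\tau(i)$.
- **(b)** Always $c(r_{h,J},r_{h,J+1})\le\rho_1/s_{h-1}$, and $\sum_{h,J}s_{h-1}^2\,c(r_{h,J},r_{h,J+1})\le\rho_1s$.
- **(c)** If $i'\le i\le i''$ all lie in $G$, then $\mathrm{in}_{\tau(i')}(x_i)\le\rho_1$ and $\mathrm{out}_{\tau(i'')}(x_i)\le\rho_1$.

*Proof.* We construct the levels in order. Suppose level $h-1$ is complete and $s_{h-1}>1$. Put $\sigma=\max(1,s_{h-1}/M)$. Let $Q_h$ be the sum of $c(x_i,x_j)$ over pairs with $\sigma/2<j-i<3\sigma$.

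**Step 1: lenses.** Call $[j\sigma,(j+1)\sigma)$ *cell* $j$. Independently for each cell, let $y_j$ be the point at a uniformly random one of its first $\lceil\sigma/2\rceil$ positions. For $i$ in cell $j$, put
$$\delta_i=c(y_{j-1},x_i)+c(x_i,y_{j+2}),\qquad w_j=c(y_j,y_{j+1})+\frac2\sigma\sum_{i\in\text{cell }j}\delta_i.$$
Every pair appearing here has index difference in $(\sigma/2,3\sigma)$, so it costs at most $2\rho/\sigma$. Each position is chosen with probability at most $2/\sigma$, so $\mathbb E\sum_jw_j\le12Q_h/\sigma^2$. We can therefore fix the $y_j$ so that
$$w_j\le10\rho/\sigma,\qquad s_{h-1}^2\sum_jw_j\le12M^2Q_h.\tag{3}$$

For $a\le b$, let $D(a,b)=\sum_{a\le j<b}w_j$, which is at least $c(y_a,y_b)$. Define the *lens*
$$\mathcal L(a,b)=\{u:\ c(y_a,u)+c(u,y_b)\le D(a,b)\}.$$
Lenses have three properties.

- **(L1)** $\mathcal L(a,b)$ is an ellipse containing $y_a$, and it can only grow when $[a,b]$ is enlarged. This follows from the triangle inequality.
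- **(L2)** At least half of the positions $i$ in cell $j$ have $\delta_i\le w_j$, by Markov's inequality. Call them *typical*. They satisfy $x_i\in\mathcal L(j-1,j+2)$.
- **(L3)** Let $r\in\mathcal L(a,b)$, $x\in\mathcal L(b,a')$ and $r'\in\mathcal L(a',b')$. If $c(r,u)+c(u,r')\le c(r,x)+c(x,r')$, then $u\in\mathcal L(a,b')$.

For (L3), note that $c(y_a,u)+c(u,y_{b'})$ is at most the cost of the walk $y_a,r,y_b,x,y_{a'},r',y_{b'}$. That walk costs at most $D(a,b')$.

**Step 2: the scale and the hubs.** Let $\Delta\in[\sigma,s_{h-1}]$ be a power of 8. To the interval $[J\Delta,(J+1)\Delta)$ associate the lens $\mathcal L(J\Delta/\sigma,(J+1)\Delta/\sigma)$. For a position $i$ in this interval, denote that lens by $\mathcal L_\Delta(i)$. Define
$$\lambda_h(\Delta)=\frac1s\sum_{i=0}^{s-1}\log\frac1{\mu_{h-1,J_{h-1}(i)}(\mathcal L_\Delta(i))}\ \in[0,H].$$
The summand is constant on each such interval.

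If $s_{h-1}\le M$, set $s_h=1$ and $t=h$. Otherwise, consider the ratios $(1+\lambda_h(\Delta))/(1+\lambda_h(8\Delta))$ for $\Delta=\sigma,8\sigma,\dots,8^{\kappa-1}\sigma$. Their product is at most $1+H$. We can therefore choose $s_h$ among these values with
$$1+\lambda_h(s_h)\le C\,(1+\lambda_h(8s_h)).\tag{4}$$
In this case $1<s_h\le s_{h-1}/8^\kappa$, so the construction ends with $t\le t_{\max}$. Different levels use different powers of 8 as $\sigma$, so $\sum_hQ_h\le\rho s$.

Put $g=s_h/\sigma$. For a window $J$ inside $[0,s)$, let $\ell_{h,J}$ be the least integer such that its lens has $\mu_{h-1,J^\uparrow}$-weight at least $2^{-\ell_{h,J}}$. The net in (R2) meets this lens, so we can choose
$$r_{h,J}\in\mathcal L(Jg,(J+1)g).\tag{5}$$
Windows outside $[0,s)$ also satisfy (5), because their hub equals $y_{Jg}$. Rule (R3) completes level $h$.

**Step 3: the description length.** Consider the potential
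$$\Phi_h=\frac1s\sum_{i=0}^{s-1}\log\frac1{\mu_{h,J_h(i)}(x_i)}.$$
It is nonnegative, and $\Phi_0=L$.

Let $h<t$. Take a typical position $i$ whose window $J=J_h(i)$ has $J\bmod8\in\{2,3,4,5\}$. By (L1) and (L2), $x_i\in\mathcal L((J-1)g,(J+2)g)$. By (5) and (L3), the update defining $\mu_{h,J}$ has
$$F_{x_i}\subseteq\mathcal L((J-2)g,(J+3)g)\subseteq\mathcal L_{8s_h}(i).$$
Such positions form at least a quarter of every aligned interval of length $8s_h$. Apply the first bound in (2) to them and the second bound to all other positions. This gives
$$\Phi_h\le\Phi_{h-1}+\log(2L^2)-\tfrac14\lambda_h(8s_h).$$
Hence $\sum_{h<t}\lambda_h(8s_h)\le4H$. With (4),
$$\frac1s\sum_{i=0}^{s-1}\sum_{h=1}^t\ell_{h,J_h(i)}\le\sum_{h=1}^t(1+\lambda_h(s_h))\le C(t+4H)+1+H\le7CH.$$
A state involves seven windows per level, so its sum of $\ell_{h,J}$ averages at most $49CH\le K/4$ over all positions. Thus (a) fails for at most $s/4$ positions.

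**Step 4: the costs.** By (5),
$$c(r_{h,J},r_{h,J+1})\le D(Jg,(J+2)g).$$
By (3), this is at most $20g\rho/\sigma\le20M^2\rho/s_{h-1}$, and the sum in (b) is at most $24M^2\rho s$. This proves (b).

For (c), define
$$f(i)=\sum_hs_{h-1}\sum_{d\in\{2,3\}}\big(c(r_{h,J_h(i)-d},x_i)+c(x_i,r_{h,J_h(i)+d})\big).$$
With $J=J_h(i)$, each bracket is at most $D((J-3)g,(J+4)g)+\delta_i$. Summed over $i$, this bound is at most $(7s_h+\sigma/2)\sum_jw_j\le s_{h-1}\sum_jw_j$. So (3) gives $\sum_if(i)\le24M^2\rho s$.

Let $G$ consist of the positions that satisfy (a) and $f(i)\le96M^2\rho$. Then $|G|\ge s/2$.

Take $i'\le i$ in $G$ and consider the terms of $\mathrm{in}_{\tau(i')}(x_i)$. If $s_h>i-i'$, then $J_h(i')$ is $J_h(i)$ or $J_h(i)-1$, so the term of level $h$ occurs in $f(i)$. For the remaining levels, route through $x_{i'}$ and use (1). The values $s_{h-1}$ of those levels sum to at most $2M(i-i')$. Therefore
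$$\mathrm{in}_{\tau(i')}(x_i)\le f(i)+f(i')+2M\rho\le\rho_1.$$
The bound on $\mathrm{out}$ is symmetric. ∎

### 2.4 A dynamic program that selects distinct points

The dynamic program cannot remember which points it has used. It selects points in groups of small diameter, called *bags*. Each bag except the last has a *sentinel*, which certifies that the points of the bag cannot occur later.

Put $\Theta=12M\rho_1$. A *certificate* is a list of bags $B_1,\dots,B_d$. Bag $B_a$ is a set of $m_a$ non-dummy points, with $1\le m_a\le s$. It comes with states $\tau_a,\tau'_a$ at positions $\pi_a\le\pi'_a$. We require the following.

- **(C1)** $\pi_{a+1}-\pi'_a\ge2(m_a+m_{a+1})$.
- **(C2)** The states agree on the hubs of common windows. At each level $h$, list the windows that occur in some state, and call consecutive entries $J<J'$ a *link*. Each link satisfies $c(r_{h,J},r_{h,J'})\le(J'-J)\rho_1/s_{h-1}$.
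- **(C3)** Each $v\in B_a$ has $\mathrm{in}_{\tau_a}(v)\le\rho_1$ and $\mathrm{out}_{\tau'_a}(v)\le\rho_1$.
- **(C4)** Some center $o_a$ has $c(o_a,v),c(v,o_a)\le3\Theta/m_a$ for all $v\in B_a$.
- **(C5)** If $a<d$, some sentinel $z_a$ has $\mathrm{out}_{\tau'_a}(z_a)\le\rho_1$ and $c(z_a,v)>\Theta/m_a$ for all $v\in B_a$.

The *size* of the certificate is $\sum_am_a$, which is at most $s$ by (C1). Its *length* is the sum of $s_{h-1}^2c(r_{h,J},r_{h,J'})$ over all links of all levels.

**Computing certificates.** For each size, a certificate of minimum length can be found in polynomial time. There are polynomially many tuples $(\tau_a,\tau'_a,m_a,o_a,z_a)$. For each tuple, we test the sentinel, test whether at least $m_a$ points meet (C3)–(C5), and take any $m_a$ of them. For a last bag we omit (C5).

At each level, a state covers an interval of seven windows, and these intervals move monotonically. Hence (C1), (C2) and the lengths of newly added links can be evaluated from consecutive states. This is a shortest path problem in an acyclic digraph whose nodes record a tuple and the size so far.

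**Lemma 5.** In a certificate of length at most $\rho_1s$, the bags are disjoint. Their concatenation has $Q=O(M^3\rho s)$, for any orders inside the bags.

*Proof.* For $a<b$, put $\Delta=\pi_b-\pi'_a\ge4$. The *level* of the pair $(a,b)$ is the least $h\ge1$ with $4s_h\le\Delta$. Then $\Delta<4s_{h-1}$, so (C1) gives
$$m_a+\dots+m_b\le\Delta/2<2s_{h-1}.\tag{6}$$
The windows $J=J_h(\pi'_a)+2$ and $J'=J_h(\pi_b)-2$ satisfy $0\le J'-J\le4M$. For all $u,v$,
$$c(u,v)\le c(u,r_{h,J})+(\text{cost of the links from }J\text{ to }J')+c(r_{h,J'},v).\tag{7}$$
For $u=z_a$ and $v\in B_b$, the right side is at most $(2+4M)\rho_1/s_{h-1}\le\Theta/m_a$. By (C5), $v\notin B_a$. So the bags are disjoint.

Now sum (7) over all $u\in B_a$, $v\in B_b$ and $a<b$. By (6), a point has at most $2s_{h-1}$ later partners and at most $2s_{h-1}$ earlier partners at level $h$. By (C3), the first and last terms contribute at most $4\rho_1s$ in total.

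Fix a link $(I,I')$ of level $h$. Every pair $(a,b)$ that uses it has $\pi'_a<Is_h<\pi_b$. So among these pairs, every left bag precedes every right bag. Applying (6) to a pair with smallest $a$ shows that the left bags contain at most $2s_{h-1}$ points. The same holds for the right bags. The link is therefore used at most $4s_{h-1}^2$ times, and all links contribute at most $4\rho_1s$.

Finally, pairs inside bags contribute at most $3\Theta s$ by (C4). ∎

**Lemma 6.** If (1) holds, some scale sequence has a certificate of size at least $s/44$ and length at most $\rho_1s$.

*Proof.* Apply Lemma 4. Write $G=\{i_1<i_2<\cdots\}$ and $x'_l=x_{i_l}$. Then $c(x'_l,x'_{l'})\le\rho/(l'-l)$ for $l<l'$.

We form bags from left to right, starting at offset $l=0$. For each power of two $m$ with $l+11m\le|G|$, put
$$X_m=\{x'_{l+3m+1},\dots,x'_{l+4m}\},\qquad z(m)=x'_{l+9m}.$$
Call $m$ *sticky* if $c(z(m),v)\le\Theta/m$ for some $v\in X_m$.

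- If some available $m$ is not sticky, take the least such $m$. Create the bag $X_m$ with sentinel $z(m)$, increase $l$ by $11m$, and continue.
- If there are available values and all are sticky, take the largest. Create $X_m$ as the last bag and stop.
- If no value is available, stop.

Give a created bag the states $\tau(i_{l+3m+1})$ and $\tau(i_{l+9m})$, where $l$ is the offset at its creation. Condition (C1) is immediate. Lemma 4 gives (C2), (C3) and the length bound. It also gives (C5), because every bag but the last has a non-sticky $m$.

Condition (C4) is trivial for $m=1$. If $m\ge2$, then $m/2$ is sticky, witnessed by some $v\in X_{m/2}$. This $v$ has index at most $l+2m$, and $z(m/2)$ has index $l+9m/2$. So all $u,u'\in X_m$ satisfy
$$c(u,u')\le c(u,z(m/2))+c(z(m/2),v)+c(v,u')\le\frac{2\rho+2\Theta+\rho}m\le\frac{3\Theta}m.$$
Any point of the bag can serve as its center.

Since $|G|\ge32$, at least one bag is created. A bag of size $m$ uses $11m$ indices, and fewer than $11m$ indices remain after a last bag of size $m$. The total size is therefore at least $|G|/22\ge s/44$. ∎

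The algorithm looks for a certificate as in Lemma 6 and fails if there is none. Since $M^3\le L^\varepsilon$, Lemma 5 completes the proof of Theorem 3. ∎

## 3. From sequences to tours

### 3.1 Lower bounds on OPT

**Lemma 7.** For every $Y\subseteq V$, we have $\sum_{u,v\in Y}p_up_v\,c(u,v)\le(2+p(Y))^2\,\mathrm{OPT}$.

*Proof.* A tour through $u$ and $v$ costs at least $c(u,v)$. Hence
$$c(T[A])\ge\sum_{u\ne v\in A\cap Y}\frac{c(u,v)}{|A\cap Y|^2}.$$
By Jensen's inequality, $\mathbb E[\,|A\cap Y|^{-2}\mid u,v\in A\,]\ge(2+p(Y))^{-2}$. Take expectations. ∎

If $p(V)\le2$, Lemma 7 shows that every tour is a 16-approximation. So assume that $p(V)>2$ and that $n$ exceeds a suitable constant.

Call $v$ *tiny* if $p_v<1/n$. The tiny vertices have total probability below 1. Put $k=4n$, and replace each non-tiny vertex by $k_v=\lceil2kp_v\rceil\le3kp_v$ co-located *copies*. The number $N$ of copies satisfies $2k\le N\le8n^2$.

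Let $\alpha=\max\{144,\lceil\alpha(8n^2)\rceil\}$, and put
$$s=\lfloor k/\sqrt\alpha\rfloor\le k/12,\qquad s'=\lceil\beta s\rceil.$$

For the analysis, list the copies in the order of an optimal tour, keeping the copies of each vertex together. Extend the list periodically to $(x_i)_{i\in\mathbb Z}$. Define
$$q_i=\sum_{j=1}^k\big(c(x_{i-j},x_i)+c(x_i,x_{i+j})\big),\qquad d(i,j)=\frac{16}{k^2}\sum_{i<l<j}q_l,\qquad \Lambda=\frac{16}{k^2}\sum_{i=1}^Nq_i.$$

**Lemma 8.** We have $\sum_{i=1}^Nq_i\le36k^2\,\mathrm{OPT}$, and thus $\Lambda=O(\mathrm{OPT})$. For $i<j$,
$$c(x_i,x_j)\le\frac{4(q_i+q_j)}{\min(j-i,k)}+d(i,j).\tag{8}$$

*Proof.* Shortcut the optimal tour to the non-tiny vertices. Suppose a copy of $v$ follows a copy of $u\ne v$ within $k$ positions. The vertices between $u$ and $v$ then have total probability at most $1/2$. So the edge $(u,v)$ is used with probability at least $p_up_v/2$. There are at most $9k^2p_up_v$ pairs of copies of $u$ and $v$, and each is counted in two of the $q_i$. This proves the first claim.

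If $j-i\le k$, averaging the triangle inequality over $x_i,\dots,x_j$ gives (8). Otherwise, split the positions strictly between $i$ and $j$ into consecutive pieces of sizes between $k/4$ and $k/2$. Walk from $x_i$ to $x_j$ through an independent uniform point of each piece. In expectation, the first and last steps cost at most $4q_i/k$ and $4q_j/k$, and the other steps cost at most $d(i,j)$ in total. ∎

### 3.2 Covering the copies by circuits

An *$R$-block* $(a,B,b)$ consists of two copies $a,b$ and a sequence $B$ of $s'$ distinct copies such that
$$c(a,v)\le R,\quad c(v,b)\le R\quad(v\in B),\qquad Q(B)\le k^2R.$$
It *covers* the copies in $B$. Note that $c(a,b)\le2R$.

An *$R$-circuit* is a cyclic list of $m\ge1$ such blocks $(a_i,B_i,b_i)$. Its *connection cost* is $\sum_ic(b_i,a_{i+1})$. It is *clean* if its connection cost is at most $7mR$ and it covers each copy at most twice.

**Lemma 9.** Given an $R$-circuit with $m$ blocks and connection cost at most $mR$, we can form a clean $R$-circuit from some of its blocks in polynomial time.

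*Proof.* Number the blocks $1,\dots,m$. Choose $i,j$ with $j-i\ge2$ as small as possible such that $B_i$ and $B_j$ share a copy $v$. If there is no such pair, the circuit is clean.

Put $m'=j-i-1$ and $\lambda=\sum_{l=i}^{j-1}c(b_l,a_{l+1})$. By minimality, blocks $i+1,\dots,j-1$ cover each copy at most twice. They form a circuit of connection cost at most $\lambda+2R$, as the walk $b_{j-1},a_j,v,b_i,a_{i+1}$ shows. If $\lambda\le5m'R$, this circuit is clean.

Otherwise $mR\ge\lambda>5m'R$, so $m>m'+2$. Delete blocks $i,\dots,j$. The walk $b_{i-1},a_i,v,b_j,a_{j+1}$ shows that the connection cost falls by at least $\lambda-2R\ge(m'+2)R$. The smaller circuit satisfies the hypothesis, and we repeat. ∎

Let $W$ be the set of uncovered copies. While $|W|\ge6s$, perform the following step. Try in increasing order $R=0$ and the powers of two that are at least $1/(k^2N)$, until one succeeds.

1. For each ordered pair $(a,b)$ of copies, allowing $a=b$, apply Theorem 3 to $\{v\in W:c(a,v),c(v,b)\le R\}$ with parameters $s$ and $\rho=sR$. Every output gives an $R$-block, because $\alpha s^2\le k^2$.
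2. Find a minimum mean cycle in the complete digraph, with loops, on these blocks. The arc from $(a,B,b)$ to $(a',B',b')$ costs $c(b,a')$.
3. If a cycle of mean at most $R$ exists, the value $R$ succeeds. Apply Lemma 9, record the clean circuit, and remove the copies it covers from $W$.

Let $q_{(1)}\ge\dots\ge q_{(N)}$ be the values $q_i$ in sorted order.

**Lemma 10.** If $|W|=w\ge6s$, then every
$$R\ \ge\ R^*(w):=\frac{9q_{(\lceil w/2\rceil)}}s+\frac{24s\Lambda}w$$
succeeds.

*Proof.* Put $q=q_{(\lceil w/2\rceil)}$. At least $w/2$ copies in $W$ have $q_i\le q$. In their cyclic order, form as many consecutive groups of $3s$ as possible. Their number is $m\ge w/(12s)$.

Let $a_j$ be the first copy of group $j$, and let $S_j$ be its middle $s$ copies. Let $a_{m+1}$ be $a_1$ one period later. Let $d_j$ be the value of $d$ between the positions of $a_j$ and $a_{j+1}$. Then $\sum_jd_j\le\Lambda$ and $R\ge9q/s+2\Lambda/m$.

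For $v\in S_j$, inequality (8) bounds each of $c(a_j,v)$, $c(v,a_{j+1})$ and $c(a_j,a_{j+1})$ by $8q/s+d_j$. Pairs of $S_j$ within $k$ positions of each other cost at most $sq$ in total. Applying (8) to the other pairs gives
$$Q(S_j)\le sq+s^2(8q/k+d_j)\le s^2(9q/s+d_j).$$

At least $m/2$ groups have $d_j\le2\Lambda/m$. For each of them, $S_j$ shows that the call for $(a_j,a_{j+1})$ returns a block. In cyclic order, these blocks have connection cost at most the sum of $c(a_j,a_{j+1})$ over the other groups. That sum is at most $(m/2)(8q/s)+\Lambda\le(m/2)R$. ∎

Since costs are integers, $R^*(w)$ is either 0 or lies between $1/(k^2N)$ and $n^{O(1)}\max c$. Each step therefore takes polynomial time and uses $R\le2R^*(w)$.

A clean circuit with $m$ blocks covers at least $ms'/2$ copies. Charge its value $mR$ equally to them, so that each pays at most $4R^*(w)/s'$. Number the copies $N,N-1,\dots$ in order of removal. Copy number $j$ is removed in a step with $w\ge\max(j,6s)$. Thus
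$$\sum_{\text{circuits}}mR\le\frac4{s'}\sum_{j=1}^N\left(\frac{9q_{(\lceil j/2\rceil)}}s+\frac{24s\Lambda}{\max(j,6s)}\right)=O\big(\alpha+\log p(V)\big)\,\mathrm{OPT}.\tag{9}$$
Here we used Lemma 8, $k^2/s^2\le4\alpha$, and $N/s\le6\sqrt\alpha\,p(V)$.

### 3.3 Joining the circuits

**Leftover vertices.** Let $X$ consist of the tiny vertices and the vertices with more than half of their copies uncovered. The latter have fewer than $12s\le k$ copies in total, so $p(X)\le2$. For a copy $z$, put
$$e(z)=\sum_{v\in X}p_v\big(c(z,v)+c(v,z)\big).$$

Take a set $Y$ of non-tiny vertices with $1\le p(Y)\le2$. It has at least $2k$ copies. By Lemma 7 for $X\cup Y$, their values $e(z)$ sum to at most $216k\,\mathrm{OPT}$. So at least $k$ copies have $e(z)\le216\,\mathrm{OPT}$. Let $P_0$ consist of $s'$ copies with the smallest values of $e$. They all satisfy this bound.

**Representatives.** For $j\ge1$, let $P_j$ be the set covered by the first block of the $j$-th circuit. These sets are disjoint, although they may meet $P_0$.

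Take a prime $P\in(N,2N]$ and independent uniform $\xi,\zeta\in\mathbb Z_P$. From each $P_j$, including $P_0$, select the element numbered $((\xi j+\zeta)\bmod P)\bmod s'$. The selections are pairwise independent, and each outcome has probability at most $2/s'$. The set $Z$ of these *representatives* contains any given copy with probability at most $4/s'$, and any two given copies with probability at most $16/s'^2$.

Visit $Z$ in the order of $(x_i)$, and apply (8) to the steps that span more than $k$ positions. This tour has expected cost at most
$$\left(\frac8{s'^2}+\frac{32}{ks'}\right)\sum_{i=1}^Nq_i+\Lambda=O(\alpha)\,\mathrm{OPT}.$$
Try all $(\xi,\zeta)$, run the constant-factor ATSP algorithm on each $Z$, and keep the cheapest result. This *master tour* costs $O(\alpha)\,\mathrm{OPT}$.

**The a priori tour.** If a copy occurs in two blocks, delete one occurrence. For each $v\notin X$, independently *designate* a uniformly random covered copy. Call a copy *on* if it is designated and its vertex is active. Each $v\notin X$ has at least $kp_v$ covered copies. So a copy is on with probability at most $1/k$, and two distinct copies are both on with probability at most $1/k^2$.

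To *serve* a block $(a,B,b)$, go from $a$ to $b$ through the copies of $B$ that are on, in order. This costs at most
$$c(a,b)+\sum_{v\in B\text{ on}}\big(c(a,v)+c(v,b)\big)+\sum_{\substack{u\text{ before }v\text{ in }B\\ \text{both on}}}c(u,v).\tag{10}$$
The expectation of (10) is at most $2R+2Rs'/k+R\le5R$.

Follow the master tour, with these excursions.

- At the representative $z$ of a circuit, go to $b_1$. Go around the circuit back to $b_1$, serving every block. Continue around to $a_1$ without serving, and return to $z$. The expected cost is at most $R+12mR+9mR+R\le23mR$.
- At the representative of $P_0$, make a round trip to each active vertex of $X$, in a fixed order. The expected cost is at most $216\,\mathrm{OPT}$.

The designations fix an order in which the vertices would be served. Let $T$ be the tour with this order. For every $A$, the tour $T[A]$ is a shortcut of the closed walk just described. By (9), its expected cost is $O(\alpha+\log p(V))\,\mathrm{OPT}$.

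After taking the expectation over $A$, our upper bound is an explicit quadratic polynomial in the indicators of the designations. The method of conditional expectations therefore fixes the designations deterministically in polynomial time. This proves Theorem 1. ∎

## 4. The lower bound

### 4.1 From clique partitions to tours

**Lemma 11.** Let $H$ be a $t$-partite graph with $t\ge2$ and parts of size $N$, and let $1\le r\le t$. We can construct an instance with $Nt^{O(t)}$ vertices, in time polynomial in that number, and a number $D>0$ such that:

1. If the vertices of $H$ can be partitioned into $N$ cliques of size $t$, then $\mathrm{OPT}\le2ND$.
2. If every clique of $H$ has at most $r$ vertices, then $\mathrm{OPT}\ge tND/(4r)$.

*Proof.* Put $M=4t^3$, $G=M^{4t}$ and $D=t^2G$. Create a point $(g,u)$ for each *stage* $g\in\{1,\dots,G\}$ and each vertex $u$ of $H$. If $u$ lies in part $i\in\{1,\dots,t\}$, this point has probability $M^{-i}$ and *rank* $(g,i)$.

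An edge is *forward* if the rank strictly increases in lexicographic order. Costs between distinct points are as follows.

- A non-forward edge costs $D$.
- A forward edge between different stages costs 0.
- A forward edge within a stage, from part $i$ to part $j$, costs $M^{i+j}$ if its endpoints are adjacent in $H$, and $M^{i+j+1}$ otherwise.

All costs are at most $D$. The triangle inequality therefore needs checking only for three points of one stage in parts $i<l<j$. There it follows from $M^{l+j}\ge M^{i+j+1}$.

*Case 1.* For each clique, make one pass through its points in all stages, in rank order. After shortcutting, at most $N$ edges are not forward edges within a pass. Each pair within one pass and one stage contributes at most 1 in expectation. The expected cost is at most $ND+NGt^2=2ND$.

*Case 2.* Consider a tour of expected cost $E$. We may assume $E\le tND$. Cut the tour at its non-forward edges into *runs*. Each such edge contributes at least $M^{-2t}D$ to $E$, so there are at most $tNM^{2t}$ runs.

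A *segment* is a nonempty intersection of a run with a stage. Its points are consecutive on the tour and lie in distinct parts, so their total probability is at most $1/2$. A segment that is not a clique therefore contributes at least $M/2$ to $E$. Such segments contain at most $t\cdot2tND/M=tNG/2$ points in total. At least $tNG/2$ points thus lie in cliques, and there are at least $tNG/(2r)$ segments.

The *span* of a run is the difference between the stages of its last and first active points, or 0 if it has none. Each segment contains an active point with probability at least $M^{-t}$, independently. So the expected number of inactive segments at either end of a run is at most $M^t-1$. A run with $\ell$ segments consequently has expected span at least $\ell-2M^t$.

Along the shortcut tour, the total decrease in stage equals the total increase, which is at least the sum of the spans. An edge that decreases the stage costs $D$ and decreases it by less than $G$. Hence
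$$E\ge\frac DG\left(\frac{tNG}{2r}-2M^t\cdot tNM^{2t}\right)=tND\left(\frac1{2r}-\frac2{M^t}\right)\ge\frac{tND}{4r}.\qquad∎$$

### 4.2 Proof of Theorem 2

The nearly linear PCP theorem [8] gives a constant $\eta\in(0,1)$ and a polynomial-time reduction with the following properties. It maps a 3CNF formula with $m$ clauses to one with $m'\le m(\log m)^{O(1)}$ clauses. If the input is satisfiable, so is the output. Otherwise, every assignment violates at least an $\eta$ fraction of the output clauses. By repeating clauses and halving $\eta$, we may assume that $m'$ is a power of two and $m'\ge m$.

Fix $\theta'$ with $1/(2-\gamma)<\theta'<\min(\theta,1)$. Write $m'=tq$, where $t$ and $q$ are powers of two and $t$ is within a factor 2 of $(m')^{\theta'}$. Put $r=\lceil2q/\eta\rceil$. Since $\theta'>1/2$, we have $q\le r\le t$ for large $m$.

**A clique gap.** We use the FGLSS graph [12] together with a disperser, as in [13]. Let $\pi:\mathbb F_t\to\mathbb F_2^{\log q}$ be a surjective $\mathbb F_2$-linear map. Label the clauses bijectively by pairs $(z,b)\in\mathbb F_t\times\mathbb F_2^{\log q}$. For $a\in\mathbb F_t$, let $S_a$ consist of the $t$ clauses with $\pi(az)=b$.

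For a uniformly random clause, the events of lying in $S_a$ are pairwise independent and have probability $1/q$. By Chebyshev's inequality, the union of any $r$ of these sets misses at most a $q/r<\eta$ fraction of the clauses.

Define a $t$-partite graph $H_0$. Part $a$ consists of the assignments to the variables of $S_a$ that satisfy $S_a$. Assignments in different parts are adjacent if they are consistent. This graph has at most $t8^t$ vertices. It has a $t$-clique if the formula is satisfiable, and no $r$-clique otherwise.

**A clique partition gap.** We take translates of $H_0$, in the manner of Ruzsa and Szemerédi [14]. Identify its vertices with distinct elements of $\mathbb F_P$, for a prime $P=2^{O(t)}$ greater than 3. Put $\phi(u)=(u,u^2,u^3)$. By Newton's identities, a sum of three values of $\phi$ determines the multiset of the three arguments.

The graph $H$ has vertices $(a,x)$ with $a\in\mathbb F_t$ and $x\in\mathbb F_P^3$. Join $(a,x)$ to $(a',y)$ if $y-x=\phi(v)-\phi(u)$ for some edge $uv$ of $H_0$ with $u$ in part $a$ and $v$ in part $a'$. Fix one such witness edge for each edge of $H$.

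If $(u_a)_a$ is a $t$-clique of $H_0$, then the cliques $\{(a,x+\phi(u_a)):a\in\mathbb F_t\}$, for $x\in\mathbb F_P^3$, partition $H$.

Conversely, suppose a triangle of $H$ has witnesses $uv$, $v'w$ and $w'u'$. Then
$$\phi(v)+\phi(w)+\phi(u')=\phi(u)+\phi(v')+\phi(w').$$
The three parts are distinct, so $u=u'$, $v=v'$ and $w=w'$. Thus the witnesses in any clique of size at least 3 are consistent, and they give a clique of the same size in $H_0$. If the formula is unsatisfiable, every clique of $H$ therefore has at most $r$ vertices.

**Conclusion.** Lemma 11 gives an instance with $n=2^{O(t\log t)}$ vertices. The gap between the two cases is at least
$$\frac t{8r}=\Omega\big(t^{\,2-1/\theta'}\big).$$
Since $2-1/\theta'>\gamma$, this exceeds any fixed multiple of $\log^\gamma n$ for large $m$. The expected cost of a given tour can be computed exactly in polynomial time. An $O(\log^\gamma n)$-approximation therefore decides satisfiability in time $2^{O(t\log t)}\le2^{O(m^\theta)}$. ∎
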